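# Deterministic Spectral Sparsification in Almost-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes a $(1\pm\varepsilon)$-spectral sparsifier with $n^{1+o(1)}$ edges in $m^{1+o(1)}$ time, for every weighted graph and every $\varepsilon=n^{-o(1)}$. For any fixed $\gamma>0$ and $\varepsilon\ge1/\mathrm{polylog}\,n$, we also obtain $\tilde O(n)$ edges in time $\tilde O(m+n^{1+\gamma})$. The best previous deterministic running time was $m^{1+o(1)}+\tilde O(n^2)$.

## 1. Introduction

Let $G$ be a graph with $n$ vertices, $m$ edges and positive weights $w$. Write $\mathcal E_G(x)=\sum_{uv}w_{uv}(x_u-x_v)^2$. A reweighted subgraph $H$ is a *$(1\pm\varepsilon)$-spectral sparsifier* if
$$(1-\varepsilon)\mathcal E_G(x)\le\mathcal E_H(x)\le(1+\varepsilon)\mathcal E_G(x)\qquad\text{for all }x\in\mathbb R^n.$$
Restricting to $x\in\{0,1\}^n$ defines a *cut sparsifier*. Randomized algorithms construct both in nearly linear time [BK96, ST11, SS11]. It has remained open whether a deterministic algorithm can do so in almost-linear time.

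### Previous results

- Batson, Spielman and Srivastava [BSS12] deterministically obtain $O(n/\varepsilon^2)$ edges in time $O(mn^3/\varepsilon^2)$. The deterministic discrepancy walk of [LWZ25] also takes large polynomial time.
- Chuzhoy, Gao, Li, Nanongkai, Peng and Saranurak [CGL+20] achieve deterministic time $m^{1+o(1)}$, but with approximation factor $n^{o(1)}$.
- Li [Li21] derandomizes enough of cut sparsification to compute a minimum cut in almost-linear time. He notes that this does not give a full $(1+\varepsilon)$-sparsifier.
- Li and Vaughn [LV26] obtain $O(n\varepsilon^{-2}\log^{24+o(1)}n)$ edges in deterministic time $m^{1+o(1)}+\tilde O(n^2\varepsilon^{-9/2})$, for polynomially bounded weights. This is the best running time we know of. It is almost linear only when $m=n^{2-o(1)}$.

### New results

Throughout, $0<\varepsilon\le1/2$, and the ratio between edge weights is unrestricted.

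**Theorem 1.** For every integer $k\ge1$, a deterministic algorithm computes a $(1\pm\varepsilon)$-spectral sparsifier with at most $n^{1+1/k}\Lambda$ edges in time $m\Lambda$, where $\Lambda=(\varepsilon^{-1}\log n)^{O(k2^k)}$. In particular, for $\varepsilon=n^{-o(1)}$ one obtains $n^{1+o(1)}$ edges in time $m^{1+o(1)}$.

**Theorem 2.** For every fixed $\gamma>0$ there is a constant $C$ such that a deterministic algorithm computes a $(1\pm\varepsilon)$-spectral sparsifier with at most $n(\varepsilon^{-1}\log n)^C$ edges in time $(m+n^{1+\gamma})(\varepsilon^{-1}\log n)^C$.

To our knowledge, both are new even for cut sparsifiers of unweighted graphs with constant $\varepsilon$. Theorem 2 uses the following fast signing algorithm.

**Theorem 3.** For every fixed $\gamma>0$ there are $c>0$ and $d_0$ such that the following holds. Given a simple $N$-vertex graph of maximum degree at most $d$, where $d\ge\max(d_0,\log^4N)$, one can deterministically compute, in time $N^{1+\gamma}d^{O(1)}$, signs $s_e\in\{\pm1\}$ with
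$$\Big|\sum_{uv}s_{uv}(x_u-x_v)^2\Big|\le d^{1-c}\|x\|^2\qquad\text{for all }x.$$

The improvement is in running time. The exponent $C$ grows as $\gamma\to0$, so the sparsifiers of [BSS12, LV26] remain smaller. We do not obtain almost-linear time for polynomially small $\varepsilon$.

### The idea and related work

Baumann and Zöcklein [BZ26], building on the robust connectivities of Kapralov and Panigrahy [KP12], sparsify without solving linear systems or computing distances. They run many cheap one-sided tests. Each test exhibits short paths in a subgraph and may fail on any given edge. The fraction of tests that an edge passes determines how aggressively it is sampled.

Our algorithm resembles this voting scheme, with a different test. Their test, a low-diameter decomposition of a random subgraph, certifies that random sampling is likely to work. Ours certifies one specific choice of edges to delete and to double. It joins short walks whose endpoints agree on more and more digits of their names, and so reduces the spectral inequality to almost linearly many scalar balance conditions. These can be satisfied greedily.

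A single test fails badly on a few edges, and removing those edges creates new failures. Voting stops this cascade. We arrange that each edge fails at most one of $T$ tests and scale its weight change by its vote. This divides the error from failures by $T$.

The digit-by-digit collisions are modeled on the parity-learning algorithm of Blum, Kalai and Wasserman [BKW03]. Sparse replacements for the square of a graph appear in [RV05], repeated peeling of spanners in [Kou14], and sparsification by signing edges in [CGP+18]. Theorem 1 is proved from scratch in Sections 2 and 3.

## 2. Tools

We assume that $G$ is simple and has no isolated vertices. We also assume that $m$ exceeds the promised size, since otherwise we return $G$. In particular, $1/\varepsilon\le n$. Weights are given in floating point, and reading or comparing them takes polylogarithmic time. Logarithms are binary unless written $\ln$.

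For a multiset $J$ of vertex pairs $a=(u,v)$ carrying signs $\sigma_a$, put
$$\mathcal E_J=\sum_{a\in J}(x_u-x_v)^2,\qquad Q_J=\sum_{a\in J}\sigma_a(x_u-x_v)^2 .$$
Inequalities between such forms are asserted for all $x$.

### 2.1 Greedy choices

Let $s_1,s_2,\dots$ be $\pm1$ variables. A *term* is plus or minus a product of variables in which the highest-numbered variable, called the *key*, occurs exactly once. The product of two terms with different keys is a term, and its key is one of the two keys. A *group* is a list of terms with distinct keys.

**Lemma 4.**

(a) Given $\Gamma$ groups of size at most $t$ and an integer $R\ge2$, a greedy algorithm assigns the variables so that the sum of each group has absolute value at most $t/R+R\ln(2\Gamma)$.

(b) Consider $\Gamma$ counters and a sequence of steps. Each step offers finitely many options, which may depend on earlier choices. Suppose that in step $i$ every option adds an amount in $[0,U_c]$ to counter $c$, and the average amount is at most $\mu_{i,c}$. Suppose the $\mu_{i,c}$ are known in advance and $\sum_i\mu_{i,c}\le U_c$. Then a greedy algorithm keeps every counter $c$ at most $U_c\log(3\Gamma)$.

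*Proof.* We use pessimistic estimators [Rag88]. Keep a list of nonnegative products, each initially 1. In every step, each product will be multiplied by a factor whose average over the options is at most 1. Choosing the option that minimizes the sum of the products therefore never increases that sum.

(a) Fix the variables in increasing order. For each group keep $\prod(1+\sigma/R)$ and $\prod(1-\sigma/R)$, taken over its terms $\sigma$ whose keys have been fixed. A step contributes at most one factor to each product, and that factor has mean 1. So every final product is at most $2\Gamma$. Now apply $\ln(1+y)\ge y-y^2$ for $|y|\le1/2$.

(b) When $y$ is added to counter $c$ in step $i$, use the factor $(1+y/U_c)/(1+\mu_{i,c}/U_c)$. The numerator is at least $2^{y/U_c}$, the denominators multiply to less than 3, and every final product is at most $\Gamma$. ∎

A step examines only the products it can change, and we use exact rational arithmetic.

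**Lemma 5.** If each key occurs at most $\mu\ge1$ times in a list of terms, then all but at most $t\mu$ of the terms can be split into groups of size exactly $t$.

*Proof.* Let the list have length $p\ge t\mu$, and let $q=\lfloor p/t\rfloor\ge\lfloor\mu\rfloor$. Sort by key and deal the first $qt$ terms cyclically into $q$ groups. ∎

### 2.2 Reduction to halving

Consider an unweighted loopless multigraph with edge set $E$ and $\nu$ non-isolated vertices. A *$(\delta,K)$-halving* is a vector $\chi\in[-1,1]^E$ such that $\chi_e=\pm1$ for all but at most $K\nu$ edges, and
$$\Big|\sum_{e=uv}\chi_e(x_u-x_v)^2\Big|\le\delta\,\mathcal E_E .$$

**Lemma 6.** Let $\delta=\varepsilon/(40\log n)$. Suppose that $(\delta,K)$-halvings of multigraphs with at most $n$ vertices and at most $m$ edges can be computed in time $\tau\ge1$ per edge. Then a $(1\pm\varepsilon)$-sparsifier of $G$ with $O(nK\log^2n)$ edges can be computed in time $m\tau\,\mathrm{polylog}\,n$.

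*Proof.* First take an unweighted multigraph. Compute $\chi$, and negate it if necessary so that at most half the edges have $\chi_e=1$. Multiply each weight by $1+\chi_e$. Output the edges with $|\chi_e|<1$, and repeat on those with $\chi_e=1$.

There are at most $\log m+1\le2\log n$ rounds, and each changes the total form by a factor $1\pm\delta$. The result is a $(1\pm\varepsilon/10)$-sparsifier with $O(K\nu\log n)$ edges and weights at most $2m$.

For weighted graphs we use the standard contraction argument [BK96, ST11]. Truncate each weight to its leading $\beta=\lceil\log(20/\varepsilon)\rceil$ bits, which loses at most an $\varepsilon/10$ fraction. The result is $G'=\sum_i2^iG_i$, where the $G_i$ are unweighted and have at most $\beta m$ edges in total. Let $Z=n^{O(1)}$ be a power of two with $Z\ge10^5\beta m^2n/\varepsilon^2$.

In $G_i$, contract the components formed by the edges of $G$ of weight at least $2^iZ$, and discard loops. One union-find pass does this for all nonempty $G_i$. Sparsify the contracted graph, and let $H_i$ be the corresponding reweighted subgraph of $G_i$. Output $H=\sum_i2^iH_i$.

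*Size.* Let $c_i$ be the number of components formed by the edges of weight at least $2^i$. All edges of $G_i$ are among these edges. So the contracted $G_i$ has $\nu_i\le2(c_{i+\log Z}-c_i)$ non-isolated vertices, and $\sum_i\nu_i\le2n\log Z=O(n\log n)$.

*Accuracy.* Obtain $x^{(i)}$ from $x$ by giving each contracted component the value of one of its vertices. Cauchy–Schwarz along a path gives
$$(x_v-x_v^{(i)})^2\le n\,\mathcal E_G(x)/(2^iZ).$$
The sum $\sum_i2^i\mathcal E_{H_i}(x^{(i)})$ is within a factor $1\pm\varepsilon/10$ of $\sum_i2^i\mathcal E_{G_i}(x^{(i)})$. By Minkowski's inequality, replacing every $x^{(i)}$ by $x$ changes the square root of either sum by at most
$$\big(\beta m\cdot2m\cdot4n\,\mathcal E_G(x)/Z\big)^{1/2}\le(\varepsilon/100)\,\mathcal E_G(x)^{1/2}.$$
Hence $\mathcal E_H(x)^{1/2}$ is within a factor $1\pm\varepsilon/5$ of $\mathcal E_G(x)^{1/2}$, which suffices. ∎

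## 3. Proof of Theorem 1

Fix $k\ge1$ and $\delta\in(0,1)$. Consider a multigraph with edge set $E$, where $|E|\le m$, and with $\nu\le n$ non-isolated vertices. Give each edge $e$ a variable $s_e$. Name the vertices by distinct strings of $k$ digits in base $b=\lceil n^{1/k}\rceil$. Set
$$\delta_j=25(\delta/25)^{2^j},\qquad\lambda_j=\delta_j/5,\qquad R=\big\lceil(25/\delta)^{2^k}\big\rceil,\qquad t=R^4\lceil\ln2m\rceil .$$
Then $\delta_0=\delta$, and $\lambda_j^2=\delta_{j+1}\ge2/R$ for $j<k$. Call a group *balanced* if its mean has absolute value at most $2/R$.

### 3.1 Eliminating the center of a star

The next lemma controls a signed star by two signed cliques on its leaves. Think of $y_i$ as the value at leaf $i$ minus the value at the center.

**Lemma 7.** Let $0<\lambda\le1$, and let $\sigma_1,\dots,\sigma_t\in\{\pm1\}$ have mean $\bar\sigma$ with $|\bar\sigma|\le\lambda^2$. For $y\in\mathbb R^t$ put
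$$Y=\sum_iy_i^2,\qquad Q'=\sum_{i,j}\sigma_i(y_i-y_j)^2,\qquad Q''=\sum_{i,j}\sigma_i\sigma_j(y_i-y_j)^2 .$$
Then $\sum_{i,j}(y_i-y_j)^2\le2tY$, and
$$\Big|\sum_i\sigma_iy_i^2-\frac{Q'}t\Big|\le3\lambda Y-\frac{Q''}{2\lambda t}.$$

*Proof.* Let $\bar y$ be the mean of $y$. Put $z_i=y_i-\bar y$, $Z=\sum z_i^2$ and $S=\sum\sigma_iz_i$. Then $Y=t\bar y^2+Z$ and $\sum_{i,j}(y_i-y_j)^2=2tZ$, which gives the first claim.

Expanding the squares gives
$$\frac{Q'}t=\sum_i\sigma_iz_i^2+\bar\sigma Z,\qquad\frac{Q''}{2t}=\bar\sigma\sum_i\sigma_iz_i^2-\frac{S^2}t .$$
By the first identity,
$$\Big|\sum_i\sigma_iy_i^2-\frac{Q'}t\Big|=\big|\bar\sigma(t\bar y^2-Z)+2\bar yS\big|\le\lambda^2Y+\lambda t\bar y^2+\frac{S^2}{\lambda t}.$$
By the second, $S^2/t\le\lambda^2Y-Q''/(2t)$. Substituting proves the lemma. ∎

There is no absolute value around $Q''$. This lets us sum the inequality over many stars and recurse on the sum.

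### 3.2 One test

**Lemma 8.** Given $E'\subseteq E$, one can compute in time $|E'|\,t^{O(k)}$ a set $F\subseteq E'$ with $|F|\le\nu b(8t)^k$, together with at most $|E'|(2t)^k$ groups of size $t$, such that every assignment $s$ that balances all these groups satisfies
$$\Big|\sum_{e=uv\in E'}s_e(x_u-x_v)^2\Big|\le\delta\,\mathcal E_{E'}+R\,\mathcal E_F .$$

*Proof.* We build $2^j$ *families* at each level $j=0,\dots,k$. A level-$j$ family is a multiset of *items*. An item $a$ consists of a walk of length $2^j$ in $E'$, running from its *hub* to its *tip*, and a term $\sigma_a$ whose key belongs to an edge of that walk. In $\mathcal E_J$ and $Q_J$, an item stands for the pair (hub, tip). Each level-$j$ family will satisfy two invariants:

1. The hub and tip of every item agree in their first $j$ digits.
2. The walks of the family traverse each edge at most $(2t)^j$ times in total.

The level-0 family consists of the edges $e\in E'$, oriented arbitrarily, with terms $s_e$.

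**Construction.** Let $J$ be a family at level $j<k$. Sort its items into at most $\nu b$ *classes*, according to the hub and the $(j+1)$st digit of the tip. By invariant 2, each key occurs at most $(2t)^j$ times. So Lemma 5 splits each class into groups of size $t$ and at most $t(2t)^j$ *leftover* items. Add all edges on the walks of leftover items to $F$.

The family $J$ has two children, $J'$ and $J''$. For every ordered pair $(a,a')$ of distinct items in a group, form the walk from the tip of $a$, through the common hub, to the tip of $a'$. Put this walk in $J'$ with term $\sigma_a$, and in $J''$ with term $\sigma_a\sigma_{a'}$.

The two tips agree in their first $j+1$ digits, and each item lies in fewer than $2t$ ordered pairs. So both invariants hold for the children.

**Counting.** Level $j$ has at most $|E'|(2t)^j$ items in total. This bounds the time and the number of groups. Counting families, classes, leftovers and walk lengths gives
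$$|F|\le\sum_{j<k}2^j\cdot\nu b\cdot t(2t)^j\cdot2^j\le\nu b(8t)^k .$$

**The inequality.** Suppose all groups are balanced. Let $C_k=0$ and $C_j=4^j+C_{j+1}/\lambda_j$. We show by downward induction that every level-$j$ family satisfies
$$|Q_J|\le\delta_j\,\mathcal E_J+C_jt^j\,\mathcal E_F.\tag{1}$$

At level $k$, every hub equals its tip, so $Q_J=0$.

Let $j<k$ and $\lambda=\lambda_j$. By Cauchy–Schwarz along each walk and invariant 2, the leftover items contribute at most $2^j(2t)^j\mathcal E_F$ to $|Q_J|$. Apply Lemma 7 to each group, with $y_a=x_{\mathrm{tip}(a)}-x_{\mathrm{hub}(a)}$, and sum over the groups. This gives $\mathcal E_{J'}=\mathcal E_{J''}\le2t\,\mathcal E_J$ and
$$|Q_J|\le(4t)^j\mathcal E_F+3\lambda\,\mathcal E_J+\frac{|Q_{J'}|}t+\frac{|Q_{J''}|}{2\lambda t}.$$
By induction, both $|Q_{J'}|/t$ and $|Q_{J''}|/t$ are at most $2\lambda^2\mathcal E_J+C_{j+1}t^j\mathcal E_F$. Since $1+1/(2\lambda)\le1/\lambda$, we obtain
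$$|Q_J|\le5\lambda\,\mathcal E_J+(4^j+C_{j+1}/\lambda)\,t^j\mathcal E_F,$$
which is (1). Finally,
$$C_0=\sum_{j<k}4^j\prod_{i<j}\lambda_i^{-1}=\sum_{j<k}(4/5)^j(25/\delta)^{2^j-1}\le R.\qquad∎$$

### 3.3 Voting

Run $T=R^2$ tests. Start with $E_1=E$. Apply Lemma 8 to $E_i$ to get $F_i$, and let $E_{i+1}=E_i\setminus F_i$. None of these sets, and none of the groups, depends on the values of the variables.

The tests produce $\Gamma\le R^2m(2t)^k$ groups in total. Write $h=\lceil\ln2m\rceil$. Since $k\le\ln R$ and $R\ge625$,
$$\ln(2\Gamma)\le h+2\ln R+k(1+4\ln R+\ln h)\le h(1+2\ln R)^2\le hR^2=t/R^2 .$$
So Lemma 4(a) finds a single assignment $s$ that balances every group of every test.

Define the *vote* $\theta_e=|\{i\le T:e\in E_i\}|/T$, and put $\chi_e=\theta_es_e$. Average the $T$ inequalities from Lemma 8. Because the sets $F_i$ are disjoint,
$$\Big|\sum_{e=uv}\chi_e(x_u-x_v)^2\Big|\le\delta\,\mathcal E_E+\frac RT\sum_{i\le T}\mathcal E_{F_i}\le\Big(\delta+\frac1R\Big)\mathcal E_E\le2\delta\,\mathcal E_E .$$
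Every edge outside $\bigcup_iF_i$ has $\theta_e=1$. Thus $\chi$ is a $(2\delta,\,Tb(8t)^k)$-halving. Each product used in Lemma 4(a) has at most $t$ factors, so the time is $t^{O(k)}$ per edge.

Take $\delta=\varepsilon/(80\log n)$. Then $t^{O(k)}=(\varepsilon^{-1}\log n)^{O(k2^k)}$, and Lemma 6 gives the first statement of Theorem 1.

If $\varepsilon=n^{-o(1)}$, then $\omega=\log n/\log(\varepsilon^{-1}\log n)$ tends to infinity. Choose $k=\lfloor\frac12\log\omega\rfloor$. Then $n^{1/k}=n^{o(1)}$ and $\Lambda=n^{O(\log\omega/\sqrt\omega)}=n^{o(1)}$. This proves Theorem 1. ∎

## 4. Proof of Theorem 3

The test of Section 3 needs degrees larger than $b$. To handle polylogarithmic degrees, we apply a variant to a power of the signed adjacency matrix. Many items then share a variable, so the digits and groups must be chosen more carefully.

We repeatedly use the fact that a matrix with absolute row sums at most $p$ and absolute column sums at most $q$ has operator norm at most $\sqrt{pq}$. In this section $k$ is fixed. Constant factors may depend on $k$, but constants hidden in exponents do not.

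### 4.1 Spread families

An item now consists only of a hub, a tip and a term. The *matrix* of a family has, in position $(u,v)$, the sum of the terms of its items with hub $u$ and tip $v$. A family is *$(D,r)$-spread* if:

- each vertex is the hub of at most $D$ items, of which at most $rD$ have any given key; and
- the same holds with tips in place of hubs.

**Lemma 9.** Let $\kappa=1/(k2^{k+4})$. Let $b$ be a sufficiently large integer, with $N\le b^k$ and $b^2\le D\le b^{40}$. Given a $(D,b^{-2})$-spread family on $N$ vertices whose terms have the form $\pm s_e$, one can assign the variables in time $ND^{O(1)}$ so that its matrix has norm at most $b^{-\kappa}D$.

*Proof.* Set
$$t=\lceil b^{1/(4k)}\rceil,\qquad L=\lceil\log(ND^6)\rceil,\qquad D_j=(4Lt)^jD,\qquad r_j=(3L)^jb^{-2}.$$
Since $L=O(\log b)$ and $b$ is large, for all $j\le k$ we have
$$bt\le D_j\le D^2,\qquad r_jD_j\ge1,\qquad4r_jbt^2\le1.\tag{2}$$
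Every use of Lemma 4 below has $\Gamma=O(bND^4)$, so $\log(3\Gamma)\le L$.

We construct $(D_j,r_j)$-spread families $J_j$, for $j=0,\dots,k$, with matrices $M_j$. We also construct partitions of the vertices into *blocks* of size at most $L^jb^{k-j}$, such that every item of $J_j$ has both ends in one block. The family $J_0$ is the input, with a single block. Step 1 is performed for $j\le k$, and Steps 2–4 for $j<k$.

**Step 1: heavy pairs.** Call a (hub, tip) pair *heavy* if it has more than $D_j/b$ items. Use Lemma 5 to split the items of each heavy pair into groups of size $t$, and record these groups. At most $tr_jD_j$ items of the pair are left over. By (2), this is at most a $1/t$ fraction. Call the items of all other pairs *light*.

**Step 2: choosing the next digit.** A *wedge of type $(u,e)$* is an ordered pair $(a,a')$ of distinct light items with a common hub, where $a$ has tip $u$ and $a'$ has key $s_e$.

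There are at most $r_jD_j^2$ wedges of each type. At most $r_jD_j^2/b$ of them have a prescribed tip for $a'$, because there are then at most $r_jD_j$ choices for $a'$ and at most $D_j/b$ choices for $a$.

Cut each block into as few *chunks* of at most $b$ vertices as possible. Color the vertices one at a time with $b$ colors, so that for every color:

- (i) each hub has at most $LD_j/b$ light items whose tip has that color;
- (ii) each type has at most $Lr_jD_j^2/b$ wedges in which the tip of $a'$ has that color;
- (iii) each chunk has at most $L$ vertices of that color.

Lemma 4(b) achieves this, with $U_c$ equal to $D_j/b$, $r_jD_j^2/b$ and $1$ for the three kinds of counter. Refine the blocks by color. By (iii), the new blocks have size at most $L^{j+1}b^{k-j-1}$.

**Step 3: filling bins.** A *class* consists of the light items with a given hub and a given tip color. Give each class $q=\lceil D_j/(bt)\rceil$ bins. Insert the items in a fixed order. An item may enter any bin of its class that holds fewer than $4Lt$ items and no item with the same key.

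By (i), at most $q/4$ bins of a class are full. By (2), at most $r_jD_j\le q/4$ contain the same key. So there are always at least $q/2$ options.

For each type, keep a counter of its wedges whose two items share a bin. One insertion adds at most $8Lt$ to a counter. A wedge inside a class contributes at most $2/q$ to the average increase in the step that inserts its later item. In such a wedge of type $(u,e)$, the tip of $a'$ has the color of $u$. So by (ii), these bounds sum to at most
$$\frac2q\cdot\frac{Lr_jD_j^2}b\le2Lt\,r_jD_j .$$
Lemma 4(b), with $U_c=8Lt\,r_jD_j$, keeps every counter at most $8L^2t\,r_jD_j$.

**Step 4: the next family.** For every ordered pair $(a,a')$ of distinct items in a bin, put an item in $J_{j+1}$ with hub $\mathrm{tip}(a)$, tip $\mathrm{tip}(a')$ and term $\sigma_a\sigma_{a'}$. Its ends lie in one new block.

A vertex $u$ is the hub of at most $4LtD_j=D_{j+1}$ new items. Of these, at most $4Lt\,r_jD_j$ inherit a given key from $a$. By Step 3, at most $8L^2t\,r_jD_j$ inherit it from $a'$. The total is at most $r_{j+1}D_{j+1}$. The same bounds hold for tips by symmetry, so $J_{j+1}$ is $(D_{j+1},r_{j+1})$-spread.

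**The assignment.** Apply Lemma 4(a), with $R=\lceil\sqrt t\rceil$, to the groups recorded in Step 1 at all levels. Each group then has mean $O(L/\sqrt t)$ in absolute value. Considering row and column sums, the heavy part of $M_j$ has norm $O(LD_j/\sqrt t)$.

Let $M_j'$ be the light part, and let $\rho_j=\|M_j\|/D_j$. At level $k$ the blocks have size at most $L^k$, so $\|M_k'\|\le L^kD_k/b$. Hence $\rho_k=O(L/\sqrt t)$.

For $j<k$, each hub has at most $bq\le2D_j/t$ bins. Cauchy–Schwarz gives
$$\|M_j'x\|^2\le\frac{2D_j}t\sum_{\text{bins }g}\Big(\sum_{a\in g}\sigma_ax_{\mathrm{tip}(a)}\Big)^2\le\frac{2D_j}t\Big(D_j\|x\|^2+x^\top M_{j+1}x\Big).$$
Therefore $\rho_j\le O(L/\sqrt t)+\sqrt{8L\rho_{j+1}}$. By induction,
$$\rho_0\le O(L)\,t^{-1/2^{k+1}}\le t^{-1/2^{k+2}}\le b^{-\kappa}.$$

There are $ND^{O(1)}$ items and wedges. Each greedy step has $D^{O(1)}$ options and affects $D^{O(1)}$ products, each with $D^{O(1)}$ factors. This gives the time bound. ∎

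### 4.2 Signing the graph

Let $\ell$ be the least positive integer with $d^\ell\ge N^{20/k}$, so that $d^\ell\le dN^{20/k}$. Put $b=\lceil d^{\ell/20}\rceil$ and $D=d^{2\ell}$. For large $d_0$, these satisfy the numerical hypotheses of Lemma 9.

**Removing dense parts of small balls.** Process the vertices $v$ in turn. In the current graph, take the subgraph induced by the ball of radius $\ell$ around $v$. Repeatedly discard from this subgraph any vertex of degree less than $d^{3/4}$. Call what remains a *piece*, and delete its edges from the graph. A piece has at most $2d^\ell$ vertices, and each vertex lies in at most $d^{1/4}$ pieces.

Orient each surviving edge of the ball away from the endpoint that was discarded first. Out-degrees are at most $d^{3/4}$ and in-degrees at most $d$. So the adjacency matrix of the surviving edges of the ball has norm at most $2d^{7/8}$. Later deletions only remove walks. Hence, in the final graph $G^*$,
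$$\text{at most }(2d^{7/8})^\ell\text{ walks of length }\ell\text{ join any two given vertices.}\tag{3}$$

**Signing the pieces.** Split a piece greedily into at most $2d$ matchings, and give all edges of a matching the same sign. Let $p=2\lceil\log N\rceil$. The Schatten $p$-norm satisfies [BCL94]
$$\Big(\tfrac12\|X+Y\|_p^p+\tfrac12\|X-Y\|_p^p\Big)^{2/p}\le\|X\|_p^2+(p-1)\|Y\|_p^2 .$$
The adjacency matrix $Y$ of a matching has $\|Y\|_p^2\le2$. Add the matchings one at a time to the current sum $X$, choosing the sign that minimizes the integer $\operatorname{tr}(X\pm Y)^p$. The signed piece then has norm $O(\sqrt{d\log N})$. Since each vertex lies in at most $d^{1/4}$ pieces, all pieces together have norm $O(d^{3/4}\sqrt{\log N})=O(d^{7/8})$.

**Signing $G^*$.** Split $G^*$ into at most $2d$ matchings and sign them one at a time, now with a separate variable for each edge. As in discrepancy walks such as [LWZ25], we make each step nearly vanish on the extreme eigenspace of the current sum.

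Let $A$ be the signed adjacency matrix of the earlier matchings, and $B$ that of the next one. Then $A^\ell BA^\ell$ is the matrix of a family. Its items are the walks of length $2\ell+1$ whose middle edge $e$ lies in the new matching and whose other edges are already signed. Such a walk has term $\pm s_e$.

Each vertex starts at most $D$ of these walks. By (3), at most
$$2(2d^{7/8})^\ell d^\ell\le b^{-2}D$$
of them have a given middle edge, provided $d_0$ is large. The same bounds hold for walks ending at a vertex. So Lemma 9 signs the matching with
$$\|A^\ell BA^\ell\|\le d^{2\ell-3\alpha\ell},\qquad\text{where }\alpha=\kappa/60.$$

Let $\xi=d^{1-\alpha}$. Let $\Pi$ project onto the span of the eigenvectors of $A$ whose eigenvalues exceed $\xi$ in absolute value. Then
$$\|\Pi B\Pi\|\le\xi^{-2\ell}\|A^\ell BA^\ell\|\le d^{-\alpha}.$$
Suppose $\|A\|\le W$, where $W\ge2\xi+1$. For a unit vector $x$, put $\zeta=\|x-\Pi x\|$. Since $\|B\|\le1$,
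$$\begin{aligned}|x^\top(A+B)x|&\le W(1-\zeta^2)+\xi\zeta^2+d^{-\alpha}+2\zeta+\zeta^2\\&\le W+d^{-\alpha}+2\zeta-\xi\zeta^2\\&\le W+d^{-\alpha}+1/\xi .\end{aligned}$$
Start with $W=2\xi+1$. After at most $2d$ matchings, the norm is $O(d^{1-\alpha})$. Adding the pieces preserves this bound.

**Balancing the degrees.** Introduce a new variable $f_u\in\{\pm1\}$ for every vertex. Since the graph is simple, for each $v$ the terms $s_{uv}f_u$ over the neighbors $u$ of $v$ form a group. Lemma 4(a), with $R=\lceil\sqrt d\rceil$, makes every such sum $O(\sqrt d\log N)=O(d^{3/4})$ in absolute value.

Replace each $s_{uv}$ by $s_{uv}f_uf_v$. This conjugates the signed adjacency matrix by a diagonal sign matrix, so its norm is unchanged. Every signed degree is now $O(d^{3/4})$ in absolute value. Hence
$$\Big|\sum_{uv}s_{uv}(x_u-x_v)^2\Big|\le O(d^{1-\alpha})\|x\|^2\le d^{1-\alpha/2}\|x\|^2 .$$

The total time is $N(d^\ell)^{O(1)}=N^{1+O(1/k)}d^{O(1)}$. Taking $k$ large in terms of $\gamma$, and $c=\alpha/2$, proves Theorem 3. ∎

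## 5. Proof of Theorem 2

We use two published results.

* **Deterministic expander decomposition** [CGL+20]. For every fixed $r\ge1$, the vertices of an unweighted $m$-edge graph can be partitioned in deterministic time $m^{1+O(1/r)+o(1)}$ so that at most $m/2$ edges join different parts, and each part induces a subgraph of conductance at least $(\log m)^{-O(r^2)}$.
* **Cheeger's inequality.** If a graph $X$ has conductance at least $\phi$, and $\bar x$ is the degree-weighted mean of $x$ on $X$, then $\sum_v\deg_X(v)(x_v-\bar x)^2\le2\phi^{-2}\mathcal E_X$.

As in [ST11, LV26], expanders convert additive error into relative error. We construct a $(\delta,K)$-halving, for $\delta=\Theta(\varepsilon/\log n)$, of a multigraph with $\nu\le n$ non-isolated vertices.

First pair up parallel edges and give each pair the values $+1$ and $-1$. This causes no error and leaves a simple graph. Apply expander decomposition, and repeat on the edges between parts. This partitions the edges into subgraphs $X$ of conductance at least $\phi=1/\mathrm{polylog}\,n$, with each vertex in $O(\log n)$ of them.

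Let $d$ be an integer chosen below. In each $X$, set $\chi_e=0$ for every edge that has an endpoint of $X$-degree less than $d$. This affects $O(\nu d\log n)$ edges in total.

For the remaining edges of $X$, split each endpoint $v$ into at most $2\deg_X(v)/d$ non-isolated copies, each of degree at most $d$. Sign the resulting simple graph by Theorem 3, and use these signs as $\chi$. Giving every copy of $v$ the value $x_v-\bar x$ shows that
$$\Big|\sum_{e=uv\in X}\chi_e(x_u-x_v)^2\Big|\le2d^{-c}\sum_v\deg_X(v)(x_v-\bar x)^2\le4d^{-c}\phi^{-2}\mathcal E_X .$$

Choose $d=(\varepsilon^{-1}\log n)^{O_\gamma(1)}$ large enough that Theorem 3 applies and $4d^{-c}\phi^{-2}\le\delta$. Summing over $X$ shows that $\chi$ is a $(\delta,O(d\log n))$-halving.

Each split graph has at most $2|E(X)|\le n^2$ vertices. So if we use Theorem 3 with exponent $\gamma/4$ and take $r$ large enough, the time is $n^{\gamma/2}d^{O(1)}$ per edge. Lemma 6 then yields a sparsifier with $n(\varepsilon^{-1}\log n)^{O_\gamma(1)}$ edges in time $mn^{\gamma/2}(\varepsilon^{-1}\log n)^{O_\gamma(1)}$.

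Finally, apply Theorem 1 to $G$ with $k=\lceil2/\gamma\rceil$ and accuracy $\varepsilon/3$. This takes time $m(\varepsilon^{-1}\log n)^{O_\gamma(1)}$ and leaves $n^{1+\gamma/2}(\varepsilon^{-1}\log n)^{O_\gamma(1)}$ edges. Run the algorithm just described on the result, again with accuracy $\varepsilon/3$. Since $(1+\varepsilon/3)^2\le1+\varepsilon$ and $(1-\varepsilon/3)^2\ge1-\varepsilon$, this proves Theorem 2. ∎
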